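# Increments for quivers with duality, the symplectic Deligne–Simpson problem and $\mathrm{Sp}(n)$ instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a numerical criterion for the existence of simple self-dual representations of a preprojective algebra, for a class of dualities that we call type C. The key idea is to reach a simple representation from the zero one by finitely many increments, each of which preserves the moment map equation. This solves the Deligne–Simpson problem for nilpotent classes in $\mathfrak{sp}_{2n}$ and for unipotent classes in $\mathrm{Sp}_{2n}$. It also decides, for every finite $\Gamma\subset \mathrm{SU}(2)$, which flat connections on $S^3/\Gamma$ are joined by an $\mathrm{Sp}(n)$ instanton of given charge.

Along the way, we show that the additive problem is solvable for arbitrary classes in $\mathfrak{sp}_{2n}$ whose minimal ranks add up to more than $4n$.

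**Contents.** 1. Introduction · 2. Quivers with duality · 3. Increments · 4. The proof of the main theorem · 5. The symplectic Deligne–Simpson problem · 6. Symplectic instantons · 7. Examples

## 1. Introduction

### 1.1. Motivation and key ideas

The Deligne–Simpson problem asks whether given conjugacy classes contain an irreducible tuple of matrices with sum zero, or with product one. For $\mathrm{GL}_n$, Kostov treated nilpotent classes, unipotent classes and generic eigenvalues [Kos04]. Crawley-Boevey solved the additive problem [CB03a], and the multiplicative one is settled in [CBH25]. For other groups, the results known to us concern special families, such as the connections with two poles in [JY23]. To our knowledge, no criterion was available for the symplectic group, even for nilpotent classes.

A similar question arises in gauge theory: for which boundary data is there an instanton on $\mathbb R^4/\Gamma$? For unitary groups the answer comes from quiver varieties [KN90], [CB01]. For cyclic $\Gamma$ and other groups, see [BF10]. For classical groups, the moduli spaces are fixed loci of involutions on quiver varieties [Nak18], [Li19]. However, this description does not say whether they are empty.

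Both problems ask when a moment map equation with a symmetry has a simple solution. Gaibisso answers a related question for bow varieties [Gai25]. He shows that an affine type A bow variety is non-empty as soon as certain inequalities hold, by building a solution from the trivial one through Hanany–Witten transitions and *increments* that preserve solvability. He also remarks that brane diagrams of types B, C and D reduce to type A by mirroring. That remark concerns diagrams only, and not moduli spaces.

We prove a geometric form of the mirroring principle in type C. We start from the zero solution and show that the type A inequalities always allow a further increment, until the solution is simple. Our increments come from a dimension count instead of explicit matrices. The principle is not formal, since it fails for orthogonal groups (Example 7.1).

Comparing a moment map fibre with an isotropic nilpotent locus is a technique due to Lusztig [Lus91] and Crawley-Boevey [CB01], [CB03b]. Dimension estimates in the presence of bilinear forms were obtained by Kraft–Procesi for chains [KP82] and by Choy for the Jordan quiver [Cho16]. Belkale and Kumar proved an analogous transfer from $\mathrm{GL}$ to $\mathrm{Sp}$ for the Hermitian eigenvalue problem [BK10].

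### 1.2. Overview

A duality on a quiver allows one to speak of self-dual representations of its preprojective algebra $\Pi$. It also determines a linear function $\tau$ on dimension vectors, which corrects the usual expected dimension. The type C condition is one inequality for $\tau$ at each vertex (Definition 2.4).

**Theorem** (see Theorem 4.1). *Consider a duality of type C and an admissible dimension vector $v\neq0$. Suppose that the quiver is framed or that $\tau(v)>0$. The following are equivalent.*

- (a) *There is a simple self-dual $\Pi$-module of dimension $v$.*
- (b) *There is a simple $\Pi$-module of dimension $v$.*
- (c) *$(\beta,v-\beta)\le -2$ for every $0<\beta<v$.*
- (d) *Every closed orbit of self-dual modules of dimension $v$ is simple or admits an increment.*

We call a tuple of matrices *irreducible* if it has no proper non-zero invariant subspace. We write Jordan types as partitions.

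**Theorem A.** *Let $C_1,\dots,C_\ell$ be non-zero nilpotent classes in $\mathfrak{sp}_{2n}(\mathbb C)$. The following are equivalent.*

- (a) *There is an irreducible tuple $A_i\in C_i$ with $\sum A_i=0$.*
- (b) *There is an irreducible tuple $M_i\in\exp C_i\subset \mathrm{Sp}_{2n}(\mathbb C)$ with $M_1\cdots M_\ell=1$.*
- (c) *There is an irreducible tuple in $\mathfrak{gl}_{2n}(\mathbb C)$ with the same Jordan types and sum zero.*
- (d) *$\sum_i\operatorname{rank}C_i\ge 4n$, and up to order the Jordan types are none of the following, where $m\ge2$:*

$$([2^m],[2^m],[2^m],[2^m]),\qquad ([3^m],[3^m],[3^m]),\qquad ([4^m],[4^m],[2^{2m}]),$$
$$([6^m],[3^{2m}],[2^{3m}]),\qquad ([4,3^{m-2},2],[3^m],[3^m]).$$

For the class $C$ of an arbitrary matrix $A$, set $r(C)=\min_{\xi\in\mathbb C}\operatorname{rank}(A-\xi)$.

**Theorem B.** *Let $C_1,\dots,C_\ell$ be any classes in $\mathfrak{sp}_{2n}(\mathbb C)$ with $\sum_i r(C_i)>4n$. Then there is an irreducible tuple $A_i\in C_i$ with $\sum A_i=0$.*

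**Theorem C.** *Let $\Gamma\subset\mathrm{SU}(2)$ be finite, let $W,U$ be symplectic representations of $\Gamma$ of dimension $2n\geq 2$, and let $k\ge0$. The following are equivalent.*

- (a) *There is a $\Gamma$-equivariant $\mathrm{Sp}(n)$ instanton on $S^4$ with $c_2=k$ and isotropy representations $U$ at $0$ and $W$ at $\infty$.*
- (b) *There is a $\mathrm U(2n)$ instanton with the same properties.*
- (c) *The following class function is the character of a (possibly zero) representation:*

$$\chi(1)=k,\qquad \chi(g)=\frac{\chi_W(g)-\chi_U(g)}{2-\operatorname{tr}g}\quad(g\ne1).$$

Theorems A and C are complete criteria, whereas Theorem B is only a sufficient condition. We do not treat non-nilpotent classes with $\sum r(C_i)\le4n$, non-unipotent classes in the group, or orthogonal groups.

Section 2 introduces dualities and Section 3 constructs increments. Section 4 proves the main theorem. Theorems A and B are proved in Section 5, and Theorem C in Section 6. Section 7 contains examples.

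## 2. Quivers with duality

### 2.1. Preprojective algebras

Let $Q$ be a finite quiver with vertex set $I$, possibly with loops, and let $\overline Q$ be its double. We write $e_i$ for the trivial paths and $E$ for the span of the arrows of $\overline Q$. Set
$$\omega=\sum_{a\in Q}(a\bar a-\bar aa),\qquad \Pi=\mathbb C\overline Q/(\omega).$$
On $\mathbb Z^I$, with standard basis $\alpha_i$, define
$$(\alpha_i,\alpha_j)=2\delta_{ij}-\dim e_jEe_i,\qquad p(\beta)=1-\tfrac12(\beta,\beta).$$
Let $\Sigma$ be the set of dimension vectors of simple $\Pi$-modules.

**Theorem 2.1** (Crawley-Boevey [CB01, Theorem 1.2 and §5]). *A non-zero $v\in\mathbb N^I$ lies in $\Sigma$ if and only if*
$$(\beta,v-\beta)\le-2\qquad\text{for all }\beta\in\mathbb N^I\text{ with }0<\beta<v. \tag{2.1}$$
*In that case $p(v)>\sum_t p(\beta_t)$ whenever $v$ is a sum of at least two vectors $\beta_t\in\Sigma$.*

A *vertex simple* is the simple module of dimension $\alpha_i$ at a loop-free vertex $i$. Taking $\beta=\alpha_j$ in (2.1) shows that the dimension vector $v$ of any other simple module satisfies
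$$(v,\alpha_j)\le0\ \text{ for all }j,\qquad\text{and hence}\qquad p(v)\ge1. \tag{2.2}$$

### 2.2. Self-dual representations

The following notion is a variant of those in [DW02] and [Li19].

**Definition 2.2.** A *duality* consists of an involution $i\mapsto i^*$ of $I$, signs $\varepsilon_i=\varepsilon_{i^*}$, and an anti-automorphism $*$ of $\mathbb C\overline Q$ such that
$$e_i^*=e_{i^*},\qquad E^*=E,\qquad \omega^*=-\omega,\qquad a^{**}=\varepsilon_i\varepsilon_ja\ \text{ for }a\in e_jEe_i .$$
A vector $v\in\mathbb N^I$ is *admissible* if $v_i=v_{i^*}$ for all $i$, and $v_i$ is even whenever $i=i^*$ and $\varepsilon_i=-1$.

For admissible $v$, fix a graded space $V$ of dimension $v$ with a non-degenerate form that pairs $V_i$ with $V_{i^*}$ and satisfies $\langle u,u'\rangle=\varepsilon_i\langle u',u\rangle$ for $u\in V_i$. Let $G$ be its group of graded isometries. On the space of representations $x$ of $\overline Q$ on $V$, define an involution $\theta$ by
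$$\langle\theta(x)(a)u,u'\rangle=\langle u,x(a^*)u'\rangle .$$
It preserves the standard symplectic form, because $\omega^*=-\omega$. Its fixed space $M$ is therefore a symplectic $G$-module, with moment map $\mu(x)=x(\omega)$. The points of $\mu^{-1}(0)\subset M$ are the *self-dual $\Pi$-modules* of dimension $v$.

The map $*$ restricts to an involution of $E_i=e_{i^*}Ee_i$. Define a linear function $\tau$ by
$$\tau(\alpha_i)=\varepsilon_i\Bigl(\delta_{ii^*}+\tfrac12\operatorname{tr}(*|_{E_i})\Bigr).$$
Replacing $\varepsilon$ by $-\varepsilon$ gives another duality, with function $-\tau$.

**Lemma 2.3.** *We have $\dim M-2\dim G=p(v)-1+\tau(v)$.*

*Proof.* For all representations of $\overline Q$ and the group $\prod\mathrm{GL}(V_i)$, the corresponding difference is $2p(v)-2$. It remains to compute two traces.

Only the arrows $i\to i^*$ contribute to the trace of $\theta$. They define bilinear forms on $V_i$, on which $\theta$ acts as $\varepsilon_i\cdot(*\otimes\text{flip})$. Thus $\operatorname{tr}\theta=\sum_i\varepsilon_i\operatorname{tr}(*|_{E_i})v_i$. The involution of $\bigoplus\mathfrak{gl}(V_i)$ with fixed space $\mathfrak g$ has trace $-\sum_{i=i^*}\varepsilon_iv_i$. The formula follows. ∎

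### 2.3. Dualities of type C

A *framing* is a distinguished loop-free vertex $\infty=\infty^*$ with $\varepsilon_\infty=1$. For a framed quiver, admissibility includes the requirement $v_\infty=1$. For an unframed quiver, the condition $i\ne\infty$ below is vacuous.

Let $J$ be the set of loop-free vertices with $j=j^*$ and $\varepsilon_j=-1$, and put $\kappa=\sum_{j\in J}\alpha_j$.

**Definition 2.4.** A duality is of *type C* if
$$\tau(\alpha_i)\ge-\tfrac12(\alpha_i,\kappa)\qquad\text{for all }i\neq\infty. \tag{2.3}$$

Equivalently, no two vertices of $J$ are adjacent, and every other vertex $i\ne\infty$ is joined to $J$ by at most $2\tau(\alpha_i)$ edges.

## 3. Increments

### 3.1. Existence of increments

In this subsection, $G$ is any complex reductive group, not necessarily connected. We let $M$ be any symplectic $G$-module, with quadratic moment map $\mu$.

Let $x\in\mu^{-1}(0)$ have a closed orbit and stabilizer $H$. The subspace $\mathfrak gx$ is isotropic, so $N=(\mathfrak gx)^\perp/\mathfrak gx$ is a symplectic $H$-module. We denote its moment map by $\mu_N$. In the representation ring of $H$,
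$$N=M-2\mathfrak g+2\mathfrak h. \tag{3.1}$$

**Definition 3.1.** An *increment* of $x$ is a point of $\mu^{-1}(0)$ whose orbit is closed and whose stabilizer is a proper subgroup of $H$. The *defect* of $x$ is
$$D(x)=\dim M-2\dim G-\dim N^H .$$

We use the standard local normal form; see [Los06], and [CB03b, §4] for quivers.

**Lemma 3.2.** *There is a Zariski neighbourhood of $0$ in $N/\!\!/H$ with the following property. If $y\in\mu_N^{-1}(0)$ lies over it and has a closed $H$-orbit, then $H_y$ is the stabilizer of a point of $\mu^{-1}(0)$ with closed $G$-orbit.*

*Proof.* Choose an $H$-stable isotropic complement $C$ to $(\mathfrak gx)^\perp$, and identify $N$ with $(\mathfrak gx\oplus C)^\perp$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ as an $H$-module.

On the slice $x+C+N$, the $\mathfrak h$-component of $\mu$ is the pullback of $\mu_N$, because $C$ is isotropic and orthogonal to $N$. The derivative at $x$ of the $\mathfrak m$-component maps $C$ isomorphically onto $\mathfrak m^*$. Hence the zero locus of that component is $H$-equivariantly étale over $N$ at $x$. The claim follows from Luna's fundamental lemma and slice theorem [Lun73]. ∎

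**Lemma 3.3.** *The intersection of $\mu^{-1}(0)$ with the null cone of $M$ has dimension at most $\frac12\dim M$.*

*Proof.* By the Hilbert–Mumford criterion, the null cone is a finite union of sets $G\cdot M^+$, where $M^+$ is the sum of the positive weight spaces of a one-parameter subgroup. Each $M^+$ is isotropic.

Let $Y$ be a component of $\mu^{-1}(0)\cap M^+$ and let $y\in Y$. The subspace $\mathfrak gy+T_yY$ is isotropic. Indeed, $\mathfrak gy$ is isotropic since $\mu(y)=0$. It is orthogonal to $T_yY$ since $\mu$ vanishes on $Y$. Finally, $T_yY\subset M^+$. Generic smoothness of $G\times Y\to G\cdot Y$ gives the bound. ∎

**Proposition 3.4.** *If $D(x)>0$, then $x$ admits an increment.*

*Proof.* Write $N=N^H\oplus N'$ as a symplectic $H$-module. By (3.1), we have $\dim N'-2\dim H=D(x)>0$. The zero fibre of the moment map on $N'$ contains $0$ and is cut out by $\dim H$ equations. So its dimension is at least $\dim N'-\dim H$, which exceeds $\frac12\dim N'$.

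By Lemma 3.3, this fibre is not contained in the null cone. It therefore contains a non-zero point $y$ with closed $H$-orbit. Since $(N')^H=0$, we have $H_y\ne H$. Rescale $y$ and apply Lemma 3.2. ∎

### 3.2. The defect of a self-dual module

We return to the setting of §2.2. Let $x\in\mu^{-1}(0)$ have a closed orbit.

The module $V$ is then semisimple. To see this, let $T$ be a maximal isotropic submodule. Every submodule of $T^\perp/T$ is non-degenerate, so $T^\perp/T$ is semisimple. A one-parameter subgroup of $G$ adapted to a composition series of $T$ thus degenerates $V$ to a semisimple module.

Write $V=\bigoplus_aS_a\otimes U_a$, with the $S_a$ simple and pairwise non-isomorphic. Put
$$\beta_a=\dim S_a,\qquad m_a=\dim U_a,\qquad p_a=p(\beta_a),\qquad \tau_a=\tau(\beta_a).$$
The form pairs the isotypic component $a$ with a component $a^*$.

If $a=a^*$, Schur's lemma shows that $S_a$ is self-dual for the signs $s_a\varepsilon$, for a unique $s_a=\pm1$. The space $U_a$ then carries a non-degenerate $s_a$-symmetric form. The stabilizer $H$ has one factor $\mathrm{GL}(U_a)$ for each pair $a\ne a^*$, and one factor $\mathrm O(U_a)$ or $\mathrm{Sp}(U_a)$ for each $a=a^*$.

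**Lemma 3.5.** *We have*
$$\dim N^H=\sum_{a\ne a^*}p_a+\sum_{a=a^*}(p_a-1+s_a\tau_a).$$
*Vertex simples contribute zero to this sum.*

*Proof.* By (3.1), $\dim N^H=\dim M^H-2\dim\mathfrak g^H+2\dim\mathfrak h^H$. The $U_a$ are pairwise non-isomorphic irreducible $H$-modules. Hence the elements of $M^H$ and $\mathfrak g^H$ have the form $\bigoplus_a y_a\otimes\mathrm{id}$.

For a pair $a\ne a^*$, the block $y_a$ is arbitrary and determines $y_{a^*}$, and $\mathfrak h^H$ gains one dimension. The pair contributes $2p_a$.

For $a=a^*$, the block $y_a$ must be compatible with the form on $S_a$, and $\mathfrak h^H$ gains nothing. By Lemma 2.3, the contribution is $p_a-1+s_a\tau_a$.

A vertex simple has $p_a=0$. If it is self-dual, it also has $s_a\tau_a=1$. ∎

## 4. The proof of the main theorem

**Theorem 4.1.** *Consider a duality of type C and an admissible $v\ne0$. Suppose that the quiver is framed or that $\tau(v)>0$. The following are equivalent.*

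- (a) *There is a simple self-dual $\Pi$-module of dimension $v$.*
- (b) *There is a simple $\Pi$-module of dimension $v$.*
- (c) *The vector $v$ satisfies the inequalities (2.1).*
- (d) *Every $x\in\mu^{-1}(0)$ with closed orbit is simple or admits an increment.*

Outline of the proof:

- The implication (a)⇒(b) is trivial, and (b)⇔(c) is Theorem 2.1.
- For (d)⇒(a), start from $x=0$ and apply increments. A descending chain of algebraic subgroups terminates, so we reach a simple module.
- We prove (c)⇒(d) in two steps. Step 1 bounds the defect from below by a sum of non-negative terms. Step 2 shows that the defect is positive.

### 4.1. Proof of Step 1

This step does not use the assumption that the quiver is framed or $\tau(v)>0$. Let $v\in\Sigma$ be admissible, and let $x$ be a non-simple point with closed orbit. Then $v$ satisfies (2.2).

Let $\nu$ be the total dimension vector of the summands of $x$ that are vertex simples at vertices $i\ne\infty$. Let $\mathcal A$ index the remaining $S_a$, so that
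$$v=\nu+\sum_{a\in\mathcal A}m_a\beta_a .$$
In the framed case, exactly one $S_a$ is non-zero at $\infty$. We call it the *framed summand*. It belongs to $\mathcal A$ and has $a=a^*$ and $m_a=s_a=1$.

For $a\in\mathcal A$ and $i\ne\infty$, we have $(\beta_a,\alpha_i)\le0$ by (2.2). This also holds for the vertex simple at $\infty$. Consequently $(\beta_a,\beta_b)\le0$ for distinct $a,b\in\mathcal A$.

Let $\kappa_0$ be the sum of the $\alpha_j$ with $j\in J$ and $\nu_j>0$. For $a\in\mathcal A$, define the non-negative integers
$$c_a=-(\beta_a,\,v-m_a\beta_a),\qquad f_a=-(\beta_a,\kappa_0).$$

**Proposition 4.2.** *We have $c_a\ge2f_a$ and $D(x)\ge\sum_{a\in\mathcal A}D_a$, where*
$$D_a=\begin{cases}(m_a^2-1)(p_a-1)+\bigl(\tfrac12m_ac_a-1\bigr)+m_a\bigl(\tau_a-\tfrac12f_a\bigr)&\text{if }a\ne a^*,\\[3pt] (m_a^2-1)(p_a-1)+\tfrac12m_a(c_a-f_a)+(m_a-s_a)\tau_a&\text{if }a=a^*.\end{cases}$$
*If $a\ne a^*$, each of the three terms of $D_a$ is non-negative. If $a=a^*$, then $D_a>0$.*

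*Proof.* For $j\in J$, the isotypic component of the vertex simple at $j$ is a non-degenerate subspace of the symplectic space $V_j$. So $\nu_j$ is even and $\nu\ge2\kappa_0$. Therefore
$$c_a\ge-(\beta_a,\nu)\ge2f_a .$$

Next we bound the two parts of $\dim M-2\dim G$. Since $(\nu,v)\le0$,
$$p(v)-1=-\tfrac12(\nu,v)-\tfrac12\sum_{a\in\mathcal A}m_a(\beta_a,v)\ \ge\ \sum_{a\in\mathcal A}\Bigl(m_a^2(p_a-1)+\tfrac12m_ac_a\Bigr).$$
We have $(\nu,\alpha_j)\le0$ whenever $\nu_j=0$, and $(v,\kappa_0)\le0$. Together with (2.3), this gives
$$\tau(\nu)\ge-\tfrac12(\nu,\kappa)\ge-\tfrac12(\nu,\kappa_0)=-\tfrac12(v,\kappa_0)-\tfrac12\sum_{a\in\mathcal A}m_af_a\ge-\tfrac12\sum_{a\in\mathcal A}m_af_a .$$
By Lemma 2.3, it follows that
$$\dim M-2\dim G\ge\sum_{a\in\mathcal A}\Bigl(m_a^2(p_a-1)+\tfrac12m_a(c_a-f_a)+m_a\tau_a\Bigr).$$
Subtracting the formula of Lemma 3.5 gives $D(x)\ge\sum D_a$.

It remains to check the signs. If $a$ is not the framed summand, then $p_a\ge1$, and (2.3) gives
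$$\tau_a\ge-\tfrac12(\beta_a,\kappa)\ge\tfrac12f_a\ge0 .$$
If $a$ is the framed summand, the first and last terms of $D_a$ vanish. So the first and last terms are always non-negative.

Suppose $v\ne m_a\beta_a$, which is automatic when $a\ne a^*$. Then (2.1), applied to $m_a\beta_a$, gives $m_ac_a\ge2$. So the middle term is non-negative if $a\ne a^*$. It is at least $\frac14m_ac_a>0$ if $a=a^*$.

Finally, suppose $v=m_a\beta_a$. Then $m_a\ge2$, since $x$ is not simple. Applying (2.1) to $\beta_a$ gives $p_a\ge2$. The first term is then positive and the middle term vanishes. ∎

### 4.2. Proof of Step 2

If some $a\in\mathcal A$ has $a=a^*$, then $D(x)>0$ by Proposition 4.2. This always happens in the framed case.

Otherwise, Lemma 3.5 and Theorem 2.1 give
$$\dim N^H=\sum_{a\in\mathcal A}p_a\le p(v)-1 .$$
Hence $D(x)\ge\tau(v)>0$.

In both cases $x$ admits an increment by Proposition 3.4. This proves Theorem 4.1. ∎

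## 5. The symplectic Deligne–Simpson problem

### 5.1. The star-shaped quiver

Let $C_1,\dots,C_\ell$ be as in Theorem A. Take the star with centre $0$ and vertices $[i,j]$, where $1\le i\le\ell$ and $j\ge1$ is less than the largest block size of $C_i$. Its arrows are $a_{ij}\colon[i,j]\to[i,j-1]$, with $[i,0]=0$. Set $v_0=2n$, and let $v_{[i,j]}$ be the rank of the $j$-th power of an element of $C_i$.

We use two facts about $\mathrm{GL}_{2n}$.

First, if $x$ is a simple $\Pi$-module of dimension $v$, then the matrices $A_i=x(a_{i1}\bar a_{i1})$ form an irreducible tuple with sum zero and the prescribed Jordan types. Every such tuple arises in this way [CB03a].

Second, such a tuple exists if and only if $\sum\operatorname{rank}C_i\ge4n$ and the types are neither special nor almost special. The same criterion governs unipotent tuples with product one [Kos04], [CB03a], [CBH25]. The *special* types are the first four families in Theorem A(d). The *almost special* ones are obtained from them by replacing two blocks of the largest size $b$, in one class, with blocks of sizes $b+1$ and $b-1$.

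In a symplectic class, odd blocks have even multiplicity. So the only symplectic almost special types are those with $b=3$, which form the fifth family. This proves (c)⇔(d) and (b)⇒(d) in Theorem A. The implication (a)⇒(c) is trivial.

Define a duality that fixes every vertex, with $a^*=\bar a$ and $\bar a^*=-a$ for $a\in Q$. Put $\varepsilon=-1$ at even distance from the centre and $\varepsilon=1$ at odd distance, as in [KP82]. Then $\tau(\alpha_i)=\varepsilon_i$, and $J$ is the set of vertices at even distance. Each vertex outside $J$ has at most two neighbours, so the duality is of type C.

The vector $v$ is admissible. Indeed, for $A\in\mathfrak{sp}_{2n}$ and $j$ even, the form $\langle A^j\cdot,\cdot\rangle$ is alternating, so $A^j$ has even rank.

For a self-dual module, the relation $(a\bar a)^*=-a\bar a$ shows that $A_i\in\mathfrak{sp}(V_0)$. Symplectic nilpotent classes are determined by their Jordan types. So (c)⇒(a) will follow once we find a simple self-dual module for every such $v\in\Sigma$.

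We record two computations. The number $-(v,\alpha_0)$ equals $\sum\operatorname{rank}C_i-4n$, and $-(v,\alpha_{[i,j]})$ is the number of blocks of size $j$ in $C_i$. Moreover, a block of size $b$ contributes $\lfloor b/2\rfloor$ to $\tau(v)$, so
$$2\tau(v)=\Bigl(\sum_i\operatorname{rank}C_i-4n\Bigr)+\#\{\text{blocks of even size}\}. \tag{5.1}$$

### 5.2. Proof of Theorem A

Let $v\in\Sigma$. By (5.1), $\tau(v)\ge0$. If $\tau(v)>0$, Theorem 4.1 gives a simple self-dual module. The next lemma treats the remaining case, in which Proposition 3.4 applies again.

**Lemma 5.1.** *If $v\in\Sigma$ and $\tau(v)=0$, then every non-simple $x$ with closed orbit has $D(x)>0$.*

*Proof.* By (5.1), the ranks add up to $4n$ and all blocks have odd size. Each size has even multiplicity, so $v=2v'$. Here $v'$ is the vector of a tuple of types of size $n$, with odd blocks and with ranks adding up to $2n$. By (2.1), $(v',v')\le-2$.

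We claim that $(v',v')\ne-2$. The number $-(v',v')$ is the sum of $|b-b'|$ over all unordered pairs of blocks lying in the same class. Suppose it equals $2$. Then one class is $[b+2,b]$ with $b$ odd, so $4$ divides $n$. Every other class has equal blocks of odd size at least $3$, and hence rank at least $2n/3$. There are at least two other classes, since each rank is less than $n$. Thus
$$n-2+\tfrac{4n}3\le2n,$$
which forces $n=4$. But $4$ has no odd divisor at least $3$. This proves the claim.

Now suppose $D(x)\le0$. The set $\mathcal A$ is non-empty, since otherwise $D(x)=p(v)-1=-2(v',v')>0$. Fix $a\in\mathcal A$. By Proposition 4.2, we have $a\ne a^*$, $m_ac_a=2$ and $\tau_a=\frac12f_a\le\frac14c_a$.

The integer $c_a=-2(\beta_a,v')+m_a(\beta_a,\beta_a)$ is even. Hence $m_a=1$, $c_a=2$ and $\tau_a\le\frac12$. Since $\beta_{a^*}=\beta_a$, we also have $c_a\ge-(\beta_a,\beta_a)=2(p_a-1)$. So $p_a$ is $1$ or $2$.

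If $p_a=2$, then $(\beta_a,v-2\beta_a)=0$. By (2.1), this forces $v=2\beta_a$. Then $(v',v')=-2$, contrary to the claim.

If $p_a=1$, then $\beta_a\in\Sigma$ is isotropic. It is therefore the minimal imaginary root $\delta$ of a subgraph of type $\widetilde D_4$, $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$. The respective values of $\tau(\delta)$ are $2,0,2,2$, so the type is $\widetilde E_6$. In that case $\delta$ equals $2$ at each vertex of its support at odd distance from the centre. The numbers $(v,\alpha_i)$ are even, and they vanish at even distance. Hence $c_a=-(\delta,v)$ is divisible by $4$, which contradicts $c_a=2$. ∎

This proves (c)⇒(a). It remains to prove (a)⇒(b).

Choose distinct points $z_1,\dots,z_\ell\in\mathbb C$, and consider the symplectic connection
$$d-s\sum_i\frac{A_i}{z-z_i}\,dz .$$
It is regular at infinity, so its monodromies $M_i(s)$ along standard loops have product one. The residues are nilpotent, hence non-resonant. So $M_i(s)$ is conjugate in $\mathrm{Sp}_{2n}$ to $\exp(2\pi\sqrt{-1}\,sA_i)$, which lies in $\exp C_i$ for $s\ne0$. Finally,
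$$M_i(s)=1+2\pi\sqrt{-1}\,sA_i+O(s^2).$$
Irreducibility is an open condition, so the tuple is irreducible for small $s\neq0$. Theorem A is proved. ∎

### 5.3. Proof of Theorem B

We may discard zero classes. Let $X_i+Y_i$ be the Jordan decomposition of an element of $C_i$, with $X_i$ semisimple. Choose a parabolic subalgebra $\mathfrak l_i\oplus\mathfrak u_i$ whose Levi factor is the centralizer of $X_i$. Choose $Z_i\in\mathfrak u_i$ such that $Y_i+Z_i$ lies in the nilpotent class $C_i'$ induced from $Y_i\in\mathfrak l_i$.

We claim that $\operatorname{rank}C_i'=r(C_i)$. By transitivity of induction and [CM93, §7.3], the type of $C_i'$ is obtained as follows. Start from the Jordan type at the eigenvalue $0$. For each pair $\pm\xi$ of non-zero eigenvalues, and each column of length $c$ of the Jordan type at $\xi$, add $2$ to the first $c$ parts and take the symplectic collapse.

The collapse repeatedly moves a box from the largest odd part of odd multiplicity to a smaller part. Since the total size is even, there is always a smaller odd part, so no new part is created. Hence the number of blocks of $C_i'$ is the largest number of blocks of $C_i$ at a single eigenvalue. This proves the claim.

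Every exceptional tuple in Theorem A has rank sum $4n$. So Theorem A applies to the classes $C'_i$. It gives elements $g_i\in\mathrm{Sp}_{2n}$ such that
$$F(s,g)=\sum_i g_i(sX_i+Y_i+Z_i)g_i^{-1}$$
vanishes at $(0,g)$, with an irreducible tuple of summands. That tuple has zero centralizer in $\mathfrak{sp}_{2n}$, so the derivative of $F$ in $g$ is surjective. By the implicit function theorem, there are irreducible solutions of $F=0$ for all small $s$.

For $s\ne0$, the operator $\operatorname{ad}(sX_i+Y_i)$ is invertible on $\mathfrak u_i$. So $sX_i+Y_i+Z_i$ is conjugate to $sX_i+Y_i$, and hence to $s(X_i+Y_i)$. Dividing the solution by $s$ proves the theorem. ∎

## 6. Symplectic instantons

### 6.1. The quiver description

We recall the equivariant ADHM correspondence [Don84], [KN90], [Nak18]. Framed $\Gamma$-equivariant unitary instantons with $c_2=k$ and isotropy $W$ at infinity correspond to a $\Gamma$-module $\mathcal V$ of dimension $k$, together with maps
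$$(B_1,B_2)\in(\mathbb C^2\otimes\operatorname{End}\mathcal V)^\Gamma,\qquad \mathsf i\in\operatorname{Hom}_\Gamma(W,\mathcal V),\qquad \mathsf j\in\operatorname{Hom}_\Gamma(\mathcal V,W).$$
These must satisfy $[B_1,B_2]+\mathsf{ij}=0$ and be stable and costable. The isotropy representation at the origin is
$$U=W+\mathbb C^2\otimes\mathcal V-2\mathcal V. \tag{6.1}$$
For $\mathrm{Sp}(n)$ instantons, $\mathcal V$ also carries a non-degenerate invariant symmetric form, the $B_1,B_2$ are self-adjoint, and $\mathsf j$ is adjoint to $\mathsf i$.

Equation (6.1) and $\dim\mathcal V=k$ say precisely that $\mathcal V$ has character $\chi$. So (a)⇒(b)⇒(c) in Theorem C.

Let $R_i$ be the irreducible representations of $\Gamma$. Let $v_i,w_i,u_i$ be their multiplicities in $\mathcal V,W,U$. Take the McKay quiver, and add a vertex $\infty$ joined to $i$ by $w_i$ edges. Stable and costable data are exactly the simple $\Pi$-modules of dimension $v=\alpha_\infty+\sum v_i\alpha_i$ [CB01]. Equation (6.1) becomes $u_i=-(v,\alpha_i)$.

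Set $R_{i^*}=R_i^*$. Put $\varepsilon_i=-1$ if $R_i$ is quaternionic, and $\varepsilon_i=1$ otherwise. Fix invariant $\varepsilon_i$-symmetric pairings between $R_i$ and $R_{i^*}$. Taking adjoints of intertwiners defines a duality, framed at $\infty$. The identity $\omega^*=-\omega$ expresses the fact that $[B_1,B_2]+\mathsf{ij}$ is skew-adjoint. Its self-dual modules are the $\mathrm{Sp}(n)$ data above.

### 6.2. Proof of Theorem C

Assume (c), and let $\mathcal V$ have character $\chi$. We check the three hypotheses needed to apply Theorem 4.1.

*The duality is of type C.* If $\Gamma$ is cyclic, then $J$ is empty. Moreover $\tau(\alpha_i)\ge0$, because self-adjointness makes each arrow $i\to i^*$ a symmetric form.

Otherwise the McKay graph is a tree, and $\tau(\alpha_i)$ is the Frobenius–Schur indicator of $R_i$. A self-dual $R_i$ is real or quaternionic according as its distance from the trivial representation is even or odd. The only non-self-dual vertices are the two far leaves of $\widetilde D_m$ for $m$ odd, and the two far arms of $\widetilde E_6$. In these two cases they are attached to a real branch vertex. Every other branch vertex is quaternionic.

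Hence a real vertex has at most two quaternionic neighbours, a non-self-dual vertex has none, and no two quaternionic vertices are adjacent. This is (2.3).

*The vector $v$ is admissible.* The function $\chi$ is real, so $v_i=v_{i^*}$. We must show that $v_j$ is even for quaternionic $j$, which only arises for non-cyclic $\Gamma$.

Let $i$ be a real vertex. Then $u_i$ and $w_i$ are even, because $U$ and $W$ are symplectic. The non-self-dual neighbours of $i$ come in dual pairs. So (6.1) shows that the sum of the $v_j$ over the quaternionic neighbours of $i$ is even.

Given a quaternionic $j$, take for $i$ its neighbour in the direction of the trivial representation. The other quaternionic neighbour of $i$, if there is one, is closer to the trivial representation. By induction on the distance, $v_j$ is even.

*The inequalities (2.1) hold.* Let $0<\beta<v$. Replacing $\beta$ by $v-\beta$ if necessary, we may assume $\beta_\infty=0$. Then
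$$-(\beta,v-\beta)=\sum_i\beta_iu_i+(\beta,\beta).$$
Both terms are non-negative. If $\beta$ is not a multiple of $\delta=\sum(\dim R_i)\alpha_i$, then $(\beta,\beta)\ge2$. If $\beta=m\delta$, the first term is $m\dim U\ge2$.

Theorem 4.1 now gives a simple self-dual module, and hence the required instanton. ∎

## 7. Examples

**Example 7.1.** The type C hypothesis cannot be dropped. Take five nilpotent classes of type $[2,2]$ in $\mathfrak{so}_4$. Their ranks add up to $10>8$, so there is an irreducible solution in $\mathfrak{gl}_4$.

However, an element of type $[2,2]$ in $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ lies in one of the two factors. Some factor contains at most two of the $A_i$. These add up to zero, so they kill a line $L\subset\mathbb C^2$. The subspace $L\otimes\mathbb C^2$ is then invariant under the whole tuple. So there is no irreducible orthogonal solution.

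**Example 7.2.** In $\mathfrak{sp}_6$, the triples $([3,3],[3,3],[4,2])$ and $([3,3],[4,2],[4,2])$ both have rank sum $12$. The first is exceptional, so it has no irreducible solution. The second has irreducible solutions, both nilpotent and unipotent. For it, $p(v)=3$ and $\tau(v)=2$, so the irreducible nilpotent solutions form a moduli space of dimension $4$.

**Example 7.3.** Let $\Gamma$ be the quaternion group, with one-dimensional representations $R_0,\dots,R_3$, where $R_0$ is trivial. Take
$$W=\mathbb C^2\oplus2R_1,\qquad U=2R_0\oplus2R_2 .$$
The integral solutions of (6.1) are
$$\mathcal V=2j\,\mathbb C^2+(j-1)R_0+(j+1)R_1+(j-1)R_2+jR_3 ,$$
of dimension $8j-1$. They are representations exactly when $j\ge1$. So an equivariant $\mathrm{Sp}(2)$ instanton with these isotropy representations exists if and only if $k\in\{7,15,23,\dots\}$.
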